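\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The hitting time for Latin boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\le n\le k$. Start with the $m\times n\times k$ zero array and change its entries to $1$ in a uniformly random order. We prove that, with high probability as $n\to\infty$, a Latin box appears at the first moment at which the empty lines no longer rule it out. In particular, the $n\times n\times n$ process contains a Latin square as soon as every line contains a $1$.

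It follows that $\log(mn)/k$ is a sharp threshold for Latin boxes of all dimensions. For Latin squares, whose threshold had been determined up to a constant factor, this gives $2\log(n)/n$.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

A \emph{line} of a three-dimensional array is obtained by fixing two coordinates, and a \emph{plane} by fixing one. Lines of the form $(i,j,\cdot)$ are \emph{shafts}. We identify a 0-1 array with the set of its $1$s, and call a line \emph{empty} if it has none. The following notion is due to Luria and Simkin \cite{LS}.

\begin{definition}
For $m\le n\le k$, a \emph{Latin box} is a set of $mn$ entries of $[m]\times[n]\times[k]$, no two of which lie on a common line.
\end{definition}

The cases $m=n=k$, $n=k$ and $m=n$ give Latin squares, Latin rectangles and proper $k$-edge-colorings of $K_{n,n}$, respectively. Write $\cM(m,n,k;p)$ for the random array that includes each entry independently with probability $p$. The \emph{random array process} adds the entries one at a time, in a uniformly random order. We want to know when these contain a Latin box. There is an evident necessary condition.

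\begin{definition}
An $m\times n\times k$ array is \emph{locally feasible} if no shaft is empty, for each $i$ at most $k-n$ of the lines $(i,\cdot,s)$ are empty, and for each $j$ at most $k-m$ of the lines $(\cdot,j,s)$ are empty.
\end{definition}

Our main result is that in the random process this condition is also sufficient. Throughout, $m$ and $k$ are arbitrary functions of $n$ with $1\le m\le n\le k$.

\begin{thm}\label{thm:hit}
With high probability, the first locally feasible array in the $m\times n\times k$ random array process contains a Latin box. In particular, when $m=n=k$, with high probability the first array with no empty line contains a Latin square.
\end{thm}

The counterpart in the binomial model is as follows.

\begin{thm}\label{thm:sharp}
Let $M\sim\cM(m,n,k;p)$. Then
\[
\Pr[M\text{ contains a Latin box}]\longrightarrow
\begin{cases}
0&\text{if } kp-\log(mn)\to-\infty,\\
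1&\text{if } kp-\log(mn)\to+\infty.
\end{cases}
\]
If $m=n=k$ and $p=(2\log n+x)/n$ with $x$ fixed, the probability tends to $\exp(-3e^{-x})$.
\end{thm}

Luria and Simkin \cite{LS} proved a hitting time theorem for $n\times n\times(1+\eps)n$ boxes, and found the order of the threshold for $(1-\eps)n\times n\times n$ boxes. They conjectured that the threshold for Latin squares has order $\log(n)/n$; the question goes back to Johansson. Sah, Sawhney and Simkin \cite{SSS} obtained the upper bound $n^{-1+o(1)}$, and Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO} improved it to $O(\log^2(n)/n)$. The conjecture was then proved by Jain and Pham \cite{JP} and by Keevash \cite{Ke}. These proofs pass through the fractional expectation-threshold theorem \cite{FKNP}, and do not give the leading constant. For the conjecture that empty lines determine the constant and the hitting time, see the survey \cite{Pe}. The analogous statement for Steiner triple systems, which we do not treat, is conjectured in \cite{SSS}. For perfect matchings in hypergraphs it is a theorem of Kahn \cite{Ka}.

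In Section \ref{sec:hit} we deduce both theorems from a completion result. It says that once a nearly regular array is given, an arbitrarily small multiple of the threshold density is enough. A \emph{partial Latin square} is a subset $P\subseteq[n]^3$ with at most one entry on each line. A line is \emph{open} if it contains no entry of $P$, and \emph{covered} otherwise.

\begin{thm}\label{thm:complete}
For every $\gamma>0$ there is $\delta>0$ such that the following holds for each fixed $c>0$. Let $P$ be a partial Latin square of order $n$ with $o(n)$ entries in each plane. Let $W$ be a set of entries that meets no covered line and has $(1\pm\delta)D$ entries on every open line, where $D\ge c\log n$. If $R\sim\cM(n,n,n;\gamma\log(n)/n)$, then with high probability $P$ extends to a Latin square contained in $P\cup W\cup R$.
\end{thm}

This is proved in Section \ref{sec:complete}. We construct a random completion of $P$ that lies mostly in $W$, and whose remaining part overlaps any fixed partial Latin square in only a tiny proportion of its entries, in the sense of an exponential moment. Each round of the fragmentation argument of \cite{ALWZ,FKNP} then shrinks the missing part by a large factor, so few rounds are needed. Saving rounds in this way is an idea of Kahn, Narayanan and Park \cite{KNP}, developed by Spiro \cite{Sp}.

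The construction also draws on earlier work. It uses an edge vortex as in \cite{KKKMO}, the local lemma distribution as in \cite{JP}, and regularity boosting as in \cite{GKLO,KSSS}. The absorber, built in Section \ref{sec:absorber}, follows the refined absorption scheme of Delcourt and Postle \cite{DP24}, which Lesgourgues and Postle \cite{LP} carried over to Latin squares. As in \cite{SSS,DKP,LP}, its triangles are randomized by boosters. Our boosters are bipyramids of logarithmic length, and the key point is the overlap estimate that they satisfy.

\subsection{Notation}

Logarithms are natural unless a base is shown, $a\pm b$ denotes a number in $[a-b,a+b]$, and w.h.p.\ means with probability tending to $1$ as $n\to\infty$. We assume that $n$ is large.

From Section \ref{sec:complete} on we work in the graph $K=K_{n,n,n}$, with vertex set $V=V_1\cup V_2\cup V_3$. Its vertices, edges and triangles are the planes, lines and entries of $[n]^3$. A \emph{packing} is a set $S$ of edge-disjoint triangles, and $\partial S$ is the graph that it decomposes. Graphs are identified with their edge sets, and $\Delta$ denotes maximum degree. Every tripartite graph is oriented from part $i$ to part $i+1$ modulo $3$, so that triangles are directed cycles. Its \emph{imbalance} is the largest absolute difference between the in-degree and out-degree of a vertex. It is \emph{balanced} if the imbalance is zero.

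\section{Proof of Theorems \ref{thm:hit} and \ref{thm:sharp}}\label{sec:hit}

Give the entries of the cube $[k]^3$ independent uniform labels in $[0,1]$. An entry is \emph{inside} if it belongs to $[m]\times[n]\times[k]$, and \emph{outside} otherwise. Let $M_p$ be the set of inside entries with label at most $p$. Then $M_p\sim\cM(m,n,k;p)$, and increasing $p$ produces the random array process. Let $\tau$ be the least $p$ for which $M_p$ is locally feasible.

The number of empty shafts of $M_p$ is binomial with mean $mn(1-p)^k$. This mean tends to infinity if $kp-\log(mn)\to-\infty$, which proves the first case of Theorem \ref{thm:sharp}. It tends to zero if $kp-\log(mn)\to\infty$.

Suppose that $k>n^4$, and take the entry of least label in each shaft. Their third coordinates are independent and uniform, so they fail to form a Latin box with probability at most $n^3/k=o(1)$. This proves both theorems for such $k$. From now on, $k\le n^4$.

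The inside entries of an order-$k$ Latin square form a Latin box, so we look for a Latin square in the cube. Let $\delta<1$ be given by Theorem \ref{thm:complete} for $\gamma=1/10$, and put
\[
D=\frac{\log k}{10},\qquad p_0=\frac Dk,\qquad p_-=\frac{\log(mn)-\log\log\log n}{k},\qquad p_+=\frac{100\log k}{k}.
\]
Then $2p_0<p_-<p_+$, and $\tau\ge p_-$ w.h.p. Let $W_0$ be the set of entries of the cube with label at most $p_0$. For $p\in[p_-,p_+]$, let $H_p$ consist of $M_p$ and the outside entries with label at most $p_+$.

A line of the cube is \emph{bad} if its number of entries in $W_0$ is not $(1\pm\delta/2)D$. It is \emph{thin} if it has at most $\sqrt{\log n}$ entries in $H_{p_-}$, and \emph{critical} if more than $0.9k$ of its entries are inside. Thin lines are bad. There are at most $5mn$ critical lines, because $(i,\cdot,s)$ is critical only if $i\le m$ and $n>0.9k$, and $(\cdot,j,s)$ only if $j\le n$ and $m>0.9k$. Two lines are \emph{adjacent} if they share an entry with label at most $p_+$, and distances refer to this relation.

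\begin{lem}\label{lem:sparse}
There is a constant $C_1$ such that w.h.p.\ the following hold.
\begin{enumerate}
\item Each plane contains at most $k/\log k$ bad lines, and each line is within distance $2$ of at most $C_1$ bad lines.
\item All thin lines are critical, and no two are within distance $2$. No two thin lines have the form $(i,\cdot,s),(i',\cdot,s)$ or the form $(\cdot,j,s),(\cdot,j',s)$.
\item At most $(\log\log n)^2$ lines are empty in $H_{p_-}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Chernoff's inequality, a line is bad with probability at most $k^{-c_1}$ for some $c_1=c_1(\delta)>0$, and a non-critical line is thin with probability at most $k^{-4}$. Any line is thin with probability at most
\[
\sum_{j\le\sqrt{\log n}}(kp_-)^j(1-p_-)^{k-j}=(mn)^{-1+o(1)}.
\]
These bounds remain valid if the labels of $O(1)$ entries on the line are prescribed.

Fix a root line and a constant $q$. A \emph{cluster} is a sequence of at most $2q$ distinct entries with labels at most $p_+$, each lying on the root or on a line through an earlier entry. The expected number of clusters is $O((kp_+)^{2q})=k^{o(1)}$. Any $q$ lines within distance $2$ of the root are among the $O(1)$ lines that meet some cluster. Condition on the labels of the cluster and of the $O(1)$ entries that lie on two of these $q$ lines. The lines then become independent.

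The second assertion of (a) therefore fails with probability at most $k^{2-c_1C_1+o(1)}$, which is $o(1)$ for large $C_1$. Likewise, the probability that a critical thin line is within distance $2$ of another thin line is at most $(mn)^{-1+o(1)}$, as $mn\ge k^{1/4}$. The lines of a plane form two classes of $k$ disjoint lines, so the first assertion of (a) follows from Chernoff's inequality.

There are $O(mn^2)$ pairs of critical lines of the two forms in (b). Each is a pair of thin lines with probability at most $(mn)^{-2+o(1)}$. This suffices if $m>0.9k$. Otherwise only the first form occurs, there are $O(m^2n)$ pairs, and the expected number of thin pairs is at most $n^{-1+o(1)}$. Finally, the expected number of empty critical lines is at most $5mne^{-kp_-}=5\log\log n$, which gives (c).
\end{proof}

Call a partial Latin square $P\subseteq[k]^3$ \emph{$p$-admissible} if:
\begin{itemize}
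\item it covers all bad lines, each of its entries lies on a bad line, and its inside entries have labels at most $p$;
\item it has at most $k/\sqrt{\log k}$ entries in each plane;
\item each open line has at most $\delta D/2$ entries of $W_0$ that lie on a covered line.
\end{itemize}

\begin{lem}\label{lem:admissible}
Assume the conclusions of Lemma \ref{lem:sparse}, and let $p\in[p_-,p_+]$. If $H_p$ has no empty line, or if $M_p$ is locally feasible, then there is a $p$-admissible $P$.
\end{lem}

\begin{proof}
For each thin line that is not empty in $H_p$, choose one of its entries in $H_p$, taking an inside entry if possible. By Lemma \ref{lem:sparse}(b), no two chosen entries share a line.

If some thin lines remain, then $M_p$ is locally feasible, so they are not shafts. For each $i\le m$, at most $k-n$ thin lines $(i,\cdot,s)$ have no entry in $M_p$. Some of these have already received entries $(i,j,s)$, with distinct $j>n$. Give each of the others a \emph{special} entry $(i,j,s)$ with $j>n$, regardless of its label, so that all these values of $j$ are distinct. Treat the lines $(\cdot,j,s)$ symmetrically, using $i>m$.

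Consider a special entry $(i,j,s)$ with $j>n$. Any other chosen entry in the plane $(\cdot,j,\cdot)$ was chosen for a thin line $(i',\cdot,s')$. Here $i'\ne i$ by construction and $s'\ne s$ by Lemma \ref{lem:sparse}(b). No other chosen entry lies on $(i,\cdot,s)$, since this line is empty in $H_p$ and special entries of the second kind have first coordinate greater than $m$. The same argument applies to the second kind. Thus we have a partial Latin square covering all thin lines, with at most $(\log\log n)^2$ special entries.

Now, while some bad line is open, add one of its entries in $H_{p_-}$ that lies on no covered line. Put $L=3(C_1+(\log\log n)^2)$. At every stage:
\begin{itemize}
\item[$(*)$] each line $\ell$ has at most $L$ entries with label at most $p_+$ that lie on a covered line other than $\ell$.
\end{itemize}
Indeed, such a covered line meets $\ell$ only once, and it passes through a special entry or through an entry chosen for a bad line within distance $2$ of $\ell$. An open bad line is not thin, and $L<\sqrt{\log n}$. Hence the procedure covers all bad lines.

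The third condition of admissibility follows from $(*)$. For the second, suppose that a plane has $x$ covered lines that are not bad. Each has at least $D/2$ entries of $W_0$. Applying $(*)$ to the $2k$ lines of the plane gives $xD/2\le 2kL$. So the plane has at most $4kL/D+k/\log k\le k/\sqrt{\log k}$ chosen entries.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:hit} and \ref{thm:sharp}]
Let $p^*$ be the least $p\in[p_-,p_+]$ for which there is a $p$-admissible $P$. W.h.p.\ $H_{p_+}$ has no empty line, so $p^*$ exists w.h.p. Reveal $W_0$ and all labels on bad lines. This determines $p^*$, and we fix a $p^*$-admissible $P$ depending only on this information.

Let $W$ be the set of entries of $W_0$ that lie on no covered line. Each open line has $(1\pm\delta)D$ entries of $W$. The entries that are not in $W_0$ and lie on no covered line still have independent uniform labels in $(p_0,1]$. Each has label at most $2p_0$ with probability at least $p_0$. By Theorem \ref{thm:complete}, w.h.p.\ $P$ can be completed with entries of label at most $2p_0<p^*$. Hence w.h.p.\ $M_{p^*}$ contains a Latin box.

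In particular $p_-\le\tau\le p^*\le p_+$ w.h.p. Lemma \ref{lem:admissible} with $p=\tau$ now gives $p^*=\tau$, which proves Theorem \ref{thm:hit}.

Suppose next that $kp-\log(mn)\to\infty$. By monotonicity we may take $p\le p_+$. The probability that $H_p$ has an empty line is at most $5mne^{-kp}+o(1)=o(1)$. Thus $p^*\le p$ w.h.p., and $M_p$ contains a Latin box.

Finally, let $m=n=k$ and $p=(2\log n+x)/n$. For fixed $j$, any $j$ lines contain $jn-O(1)$ entries. Hence the $j$-th factorial moment of the number of empty lines tends to $(3e^{-x})^j$. This number is therefore asymptotically Poisson, and the last assertion follows from Theorem \ref{thm:hit}.
\end{proof}

\section{Proof of Theorem \ref{thm:complete}}\label{sec:complete}

Put
\[
G=K\setminus\partial P,\qquad z=n/4,\qquad \xi=(\log n)^{-5}.
\]
The graph $G$ is balanced, and $\Delta(K\setminus G)=o(n)$. The first lemma describes the distribution that we need.

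\begin{lem}\label{lem:frag}
Fix $0<\rho<1/2$ and $\gamma>8e/\log(1/(2\rho))$. Let $A$ be a random packing in $K$ such that
\begin{equation}\label{eq:overlap}
\E(1+z)^{|A\cap S|}\le 2e^{\rho|S|}\qquad\text{for every packing }S.
\end{equation}
Then w.h.p.\ $R\sim\cM(n,n,n;\gamma\log(n)/n)$ contains a packing in the support of $A$.
\end{lem}

The last triangles of $A$ will come from the following absorber.

\begin{pr}\label{pr:absorber}
One can randomly choose edge-disjoint graphs $X,B\subseteq G$, together with a triangle decomposition $\cD(Y)$ of $B\cup Y$ for every balanced $Y\subseteq X$, so that the following hold.
\begin{enumerate}
\item Always $\Delta(X\cup B)=o(n)$, the imbalance of $X$ is at most $n^{2/3}$, and any two vertices in different parts have at least $\xi^2n/2$ common neighbors in $X$.
\item For each fixed $\lambda\ge1$ and every $U\subseteq K$,
\[
\E\lambda^{|U\cap(X\cup B)|}\le(1+o(1))e^{O_\lambda(|U|/\log n)}.
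\]
\item For every packing $S$,
\[
\E\max_Y\,(1+z)^{|\cD(Y)\cap S|}\le(1+o(1))e^{O(|S|/\log n)}.
\]
\end{enumerate}
The error terms are uniform in $U$ and $S$.
\end{pr}

A set of triangles can be viewed as a $3$-uniform hypergraph whose vertices are graph edges. This hypergraph is \emph{linear}, meaning that two vertices lie in at most one hyperedge, and its matchings are packings. The next two lemmas are proved in Appendix \ref{app:match}.

\begin{lem}\label{lem:mark}
Let $D$ be larger than a suitable absolute constant, and let $\cH$ be a linear $3$-uniform hypergraph with degrees at most $2D$. Mark either its edges or its vertices, independently with probability $\theta$. In the first case, count the marked edges at each vertex $v$. In the second, count for each $v$ and each $i\in\{0,1,2\}$ the edges at $v$ with exactly $i$ marked vertices other than $v$.

With positive probability all the counts are within $D^{2/3}$ of their means. Conditioning on this multiplies the probability of an event by at most $\exp(je^{-D^{1/4}})$, if the event depends only on $j$ of the marks and on independent randomness.
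\end{lem}

\begin{lem}\label{lem:match}
For every $\eps>0$ there are $\delta,C>0$ with the following property. A linear $3$-uniform hypergraph with all degrees $(1\pm\delta)D$, where $D\ge C$, has a random matching $M$ such that for all sets $T$ of edges and $U$ of vertices,
\[
\Pr[T\subseteq M\text{ and }M\text{ covers no vertex of }U]\le(C/D)^{|T|}\eps^{|U|}.
\]
\end{lem}

A graph $Q\subseteq K$ is \emph{$\eta$-typical} if any $j\le6$ vertices outside a part $V_i$ have $(1+o(1))\eta^jn$ common neighbors in $V_i$. The last lemma restores regularity between applications of Lemma \ref{lem:match}. Its proof is in Appendix \ref{app:boost}.

\begin{lem}\label{lem:boost}
There is an absolute constant $\eps_0>0$ such that the following holds for $\eta\ge n^{-1/100}$. Let $Q,Y\subseteq K$ be edge-disjoint, let $Q$ be $\eta$-typical, and let $Q\cup Y$ have imbalance $o(\eta n)$. Suppose that for all $u,v$ in different parts,
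\begin{equation}\label{eq:sparseY}
\Delta(Y)\le\eta n\qquad\text{and}\qquad|\{w:uw\in Y,\ vw\in Q\}|\le\eps_0\eta^2n.
\end{equation}
Then some set of triangles of $Q\cup Y$ covers each edge of $Q\cup Y$ exactly $(1+o(1))\eta^2n/2$ times.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Choose $\rho$ so that Lemma \ref{lem:frag} applies with the given $\gamma$. Let $\eps=\min(\eps_0,1)/100$, and let $C$ be the corresponding constant in Lemma \ref{lem:match}. Fix $0<\eta<1/2$ with $33C\eta\le\rho/2$. Choose $\delta<1/3$ so that Lemma \ref{lem:match} holds with $\eps\eta$ and $3\delta$ in place of $\eps$ and $\delta$. Put $\eta_i=2^{-i}\eta$, and let $I$ be the first index with $\eta_I\le\xi^5$. We complete $P$ by a randomized algorithm. If it aborts, all sets that it has not yet defined are taken to be empty.

\smallskip\noindent\textbf{Step 1: The absorber.}
Sample $X,B,\cD$ from Proposition \ref{pr:absorber}. Abort if some edge of $G$ lies in more than $\delta D$ triangles of $W$ that have another edge in $X\cup B$. For a given edge, apply Proposition \ref{pr:absorber}(b) to the at most $4D$ other edges of its triangles in $W$, with $\lambda=e^{4/(c\delta)}$. By Markov's inequality, the edge causes an abort with probability at most $e^{-4D/c+o(D)}\le n^{-3}$. So this step succeeds w.h.p.

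\smallskip\noindent\textbf{Step 2: The levels.}
The triangles of $W$ within $G'=G\setminus(X\cup B)$ form a linear hypergraph on the edges of $G'$, with degrees $(1\pm2\delta)D$. Mark the edges of $G'$ with probability $\theta=\eta_1+\dots+\eta_I$, conditioned as in Lemma \ref{lem:mark}. Let $Q_0$ be the set of unmarked edges. Distribute the marked edges independently among $Q_1,\dots,Q_I$, choosing $Q_i$ with probability $\eta_i/\theta$. Every edge of $Q_0$ lies in $(1\pm3\delta)(1-\theta)^2D$ triangles of $W$ within $Q_0$.

For $i\ge1$, each count in the definition of typicality of $Q_i$ depends on at most $6n$ marks. By Chernoff's inequality and Lemma \ref{lem:mark}, the probability that it is not $1\pm1/\log n$ times its unconditioned mean is at most
\[
2\exp\big(-\Omega(\eta_I^6n/\log^2n)+6ne^{-D^{1/4}}\big)=n^{-\omega(1)}.
\]
Here we used that $e^{D^{1/4}}$ exceeds every fixed power of $\log n$. Abort if such a deviation occurs. Otherwise each $Q_i$ with $i\ge1$ is $\eta_i$-typical, uniformly in $i$.

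\smallskip\noindent\textbf{Step 3: Packing level by level.}
Apply Lemma \ref{lem:match} with parameter $\eps\eta$ to the triangles of $W$ within $Q_0$. This gives a packing $P_0\subseteq W$. Let $Y_1=Q_0\setminus\partial P_0$.

For $i=1,\dots,I$ in turn, put $G_i=Q_i\cup Y_i$, and abort unless $Q_i,Y_i,\eta_i$ satisfy \eqref{eq:sparseY}. The graph $G_i\cup Q_{i+1}\cup\dots\cup Q_I\cup X$ is balanced, because its complement in $K$ is decomposed by $P\cup\cD(\emptyset)\cup P_0\cup\dots\cup P_{i-1}$. Hence $G_i$ has imbalance at most $n^{2/3}+\sum_{j>i}o(\eta_jn)=o(\eta_in)$. If $i<I$, take the triangles of $G_i$ provided by Lemma \ref{lem:boost}, and apply Lemma \ref{lem:match} to them with parameter $\eps$. Call the resulting packing $P_i$, and let $Y_{i+1}=G_i\setminus\partial P_i$.

\smallskip\noindent\textbf{Step 4: Completion.}
We have $\Delta(G_I)\le4\xi^5n$. Extend the edges $uv\in G_I$, one at a time, to triangles $uvw$. Choose the apex $w$ uniformly, subject to $uw,vw$ being unused edges of $X$ and $w$ having been an apex fewer than $\xi^{5/2}n$ times. At most $6\xi^{5/2}n$ vertices violate the last condition, and each vertex meets $O(\xi^{5/2}n)$ used edges of $X$. So there are always at least $\xi^2n/4$ choices. Call this packing $P_I$.

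The graph $Y=X\setminus\partial P_I$ is balanced, again because its complement has a triangle decomposition. Put $P'=P_1\cup\dots\cup P_I$ and $A=P'\cup\cD(Y)$. Then $P\cup P_0\cup A$ is a Latin square.

\smallskip\noindent\textbf{Analysis.}
Condition on the outcome of Step 1. Let $q_i=2C/(\eta_i^2n)$ for $1\le i<I$, and $q_I=4/(\xi^2n)$. Let $U$ be a set of edges, each with indices $0\le j(e)\le i(e)\le I$ where $i(e)\ge1$. For any sets of triangles $T_1,\dots,T_I$,
\begin{multline}\label{eq:history}
\Pr\big[e\in Q_{j(e)}\cap G_{i(e)}\text{ for all }e\in U,\text{ and }T_i\subseteq P_i\text{ for all }i\big]\\
\le\prod_{e\in U}2\eta_{j(e)}\eps^{i(e)-j(e)}\prod_{i=1}^Iq_i^{|T_i|}.
\end{multline}
To see this, expose the steps in order. Step 2 contributes a factor $2\eta_{j(e)}$ for each $e$ with $j(e)\ge1$, by Lemma \ref{lem:mark}. The choice of $P_0$ contributes $\eps\eta$ for each $e$ with $j(e)=0$. For $i\ge1$, the choice of $P_i$ contributes $q_i^{|T_i|}$, and a factor $\eps$ for each $e$ with $j(e)\le i<i(e)$, since these edges must stay uncovered.

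We have $\sum_{j<i}2\eta_j\eps^{i-j}\le8\eps\eta_i$ and $\sum_{j\le i}2\eta_j\eps^{i-j}\le4\eta_i$. Summing \eqref{eq:history} over the indices $j(e)$ gives
\[
\Pr[U\subseteq Y_i,\ U'\subseteq Q_i]\le(8\eps\eta_i)^{|U|}(2\eta_i)^{|U'|}.
\]
With $a=\lceil\eta_in\rceil$ and $b=\lceil100\eps\eta_i^2n\rceil$, the probability of aborting at level $i$ is thus at most
\[
3n\binom{2n}{a}(8\eps\eta_i)^a+9n^2\binom nb(16\eps\eta_i^2)^b\le3n2^{-a}+9n^22^{-b}=n^{-\omega(1)}.
\]
Therefore the algorithm succeeds w.h.p.

A triangle of $P_i$ has three edges in $G_i$ if $i<I$. If $i=I$, its unique edge outside $X$ is in $G_I$. Given a packing $T$, sum \eqref{eq:history} over all partitions $T=T_1\cup\dots\cup T_I$ and over the indices $j(e)$ of these edges. We get
\[
\Pr[T\subseteq P']\le\Big(\sum_{i=1}^{I-1}(4\eta_i)^3q_i+4\eta_Iq_I\Big)^{|T|}\le\Big(\frac{129C\eta}{n}\Big)^{|T|}.
\]
Consequently, for every packing $S$ and every outcome of Step 1,
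\[
\E(1+z)^{|P'\cap S|}=\sum_{T\subseteq S}z^{|T|}\Pr[T\subseteq P']\le e^{33C\eta|S|}\le e^{\rho|S|/2}.
\]
Multiply by the maximum in Proposition \ref{pr:absorber}(c) and average over Step 1. This shows that $A$, conditioned on success of the algorithm, satisfies \eqref{eq:overlap}. By Lemma \ref{lem:frag}, w.h.p.\ $R$ contains a possible value of $A$. Together with $P$ and a corresponding $P_0\subseteq W$, it forms the required Latin square.
\end{proof}

It remains to prove the ingredients. For the first we use the planting argument of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

\begin{proof}[Proof of Lemma \ref{lem:frag}]
We begin with a single round. Let $F$ be a random packing with law $\nu$, such that $|F|\le\ell$ and $\E(1+z)^{|F\cap S|}\le4e^{\rho|S|}$ for all packings $S$. Let $R'\sim\cM(n,n,n;q)$ be independent of $F$, where $q=b/z$ and $b\ge1$. For $j>0$ put $a=2(e^{\rho\ell}b^{-j})^{1/2}$. We claim that with probability at least $1-2a$, some $F'$ in the support of $\nu$ satisfies
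\begin{equation}\label{eq:round}
F'\subseteq F\cup R'\qquad\text{and}\qquad|F'\cap F|<j.
\end{equation}
Let $Z(H)=\sum_{F'\subseteq H}\nu(F')q^{-|F'|}$. Then $\Pr[F\cup R'=H]=Z(H)\Pr[R'=H]$, so $\Pr[Z(F\cup R')\le a]\le a$. Given $F$, the terms of $Z(F\cup R')$ with $|F'\cap F|\ge j$ have expected sum
\[
\sum_{F':|F'\cap F|\ge j}\nu(F')q^{-|F'\cap F|}\le b^{-j}\sum_{F'}\nu(F')z^{|F'\cap F|}\le a^2.
\]
By Markov's inequality their sum exceeds $a$ with probability at most $a$. Outside these two events some other term is present, which proves the claim.

Let $\ell_i=(2\rho)^in^2$ for $0\le i\le r$, where $r$ is the first index with $\ell_r\le L:=\frac12\log\log n$. Set $\ell_{r+1}=0$. Take independent random arrays $R_1,\dots,R_r$ of density $e/z$, and $R_{r+1}$ of density $e^L/z$. The densities sum to less than $\gamma\log(n)/n$, so we may assume that all these arrays lie in $R$.

Let $F_i(A)$ be a smallest subset of $A$ whose union with $R_1\cup\dots\cup R_i$ contains a member of the support of $A$, with ties broken by a fixed rule. Put
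\[
\alpha_i=\Pr\big[\,|F_i(A)|>\ell_i\mid R_1,\dots,R_i\big],
\]
so that $\alpha_0=0$. If $\alpha_i\le1/2$, the claim applies to $F=F_i(A)$ conditioned on $|F_i(A)|\le\ell_i$, with $R'=R_{i+1}$. Whenever \eqref{eq:round} holds, $|F_{i+1}(A)|\le|F'\cap F|<j$. Take $j=\ell_{i+1}$ if $i<r$, and $j=1$ if $i=r$. Then, on the event $\alpha_i\le1/2$, the conditional expectation of $\max(\alpha_{i+1}-\alpha_i,0)$ is at most $4e^{-\rho\ell_i/2}$ for $i<r$, and at most $4e^{-(1-\rho)L/2}$ for $i=r$.

These bounds sum to $o(1)$. By Markov's inequality, w.h.p.\ no $\alpha_i$ exceeds $1/2$. In that case $F_{r+1}(A)=\emptyset$ for some value of $A$, as required.
\end{proof}

\section{Proof of Proposition \ref{pr:absorber}}\label{sec:absorber}

We first build the absorber with an unlimited supply of new vertices, and then map it into $G$ at random. A \emph{flow} on a graph is a function with $f(x,y)=-f(y,x)$ on pairs of adjacent vertices. Its divergence is $\dv f(x)=\sum_yf(x,y)$, and it is a \emph{circulation} if $\dv f=0$. We identify a walk with the unit flow along it.

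\subsection{Two lemmas}

The first lemma breaks circulations on a hypercube into its $4$-cycles, which we call \emph{squares}.

\begin{lem}\label{lem:cube}
Let $\kappa$ be even. Every integer circulation $f$ on the hypercube $\{0,1\}^h$ with $|f|\le\kappa$ is a sum of oriented squares, each taken at most $\kappa$ times.
\end{lem}

\begin{proof}
We use induction on $h$. For $h\le1$ we have $f=0$. By the integrality theorem for circulations, the values of $f/2$ can be rounded up or down to give an integer circulation $f_0$. Both $f_0$ and $f_1=f-f_0$ are bounded by $\kappa/2$. Let $g_b$ be the projection of $f_b$ to the facet $x_1=b$, in which the values on edges with the same image are added. This is a circulation bounded by $\kappa$.

For each edge of the opposite facet, take the square spanned by the edge and its projection, with coefficient the value of $f_b$ on the edge. The sum of these squares agrees with $f_b-g_b$ on both facets. It therefore agrees everywhere, since a circulation supported on a matching is zero. So $f-g_0-g_1$ is an integer combination of squares that meet both facets, with coefficients of absolute value at most $\kappa$. Apply the induction hypothesis to $g_0$ and $g_1$.
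\end{proof}

The second is a two-sided variant of Montgomery's robust matching template \cite{Mo}.

\begin{lem}\label{lem:template}
For every $N$ there is a bipartite graph of maximum degree at most $48$, with $N$ ordinary and $N$ spare vertices on each side, which has a perfect matching after any equal numbers of ordinary vertices are deleted from the two sides.
\end{lem}

\begin{proof}
By \cite{MSS} there is a $24$-regular bipartite multigraph with sides of size $N$ whose nontrivial eigenvalues have absolute value at most $2\sqrt{23}<24/\sqrt6$. Suppose that sets of sizes $\alpha N\le\beta N$ on opposite sides span no edge. The expander mixing lemma gives $\alpha\beta\le(1-\beta)/6$. If $\beta>1/3$ this implies $2\alpha+\beta\le1$, and otherwise the same inequality is trivial.

Replace each vertex by an ordinary and a spare copy, joining all copies of adjacent vertices. Delete $j$ ordinary vertices from each side. An independent set whose two sides project to sets of sizes $\alpha N\le\beta N$ has at most $2\alpha N+\beta N+(N-j)\le2N-j$ vertices. K\H{o}nig's theorem now gives a perfect matching.
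\end{proof}

\subsection{The abstract absorber}

Let $h=\lceil\log_2(3n)\rceil$, and identify $V$ with a subset of $\{0,1\}^h$. The other vertices of the hypercube are new vertices, which we assign to part $1$. The \emph{route} of an edge $u\to v$ of $K$ is the hypercube path from $v$ to $u$ that corrects the differing coordinates from left to right. A hypercube edge is on at most $2^h<6n$ routes.

Let $\kappa=2\lceil6\xi n\rceil$, and choose $X$ by keeping each edge of $G$ independently with probability $\xi$. By Chernoff's inequality, w.h.p.\ $\Delta(X)\le3\xi n$, the imbalance and common neighborhoods of $X$ are as in (a), and each hypercube edge is on the routes of at most $\kappa$ edges of $X$. We condition on this event.

\smallskip\noindent\textbf{Cycles.}
A \emph{user} is either the route of an edge of $X$, or one of $\kappa$ copies of an oriented square. A directed hypercube edge $(x,y)$ is traversed by at most $N:=\kappa h$ users. For each $(x,y)$ add $2N$ \emph{links}. These are directed paths from $x$ to $y$ with new inner vertices, of the length in $\{2,3,4\}$ that is compatible with the parts of $x$ and $y$. Declare $N$ of them ordinary and $N$ spare, and give each user of $(x,y)$ its own ordinary link. Place a copy of the template of Lemma \ref{lem:template} between the links for $(x,y)$ and those for $(y,x)$.

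Let $\cC$ consist of the following directed cycles: each edge of $X$ together with the links of its route, the four links of each copy of a square, and each pair of links adjacent in a template. Every edge lies in $O(1)$ members of $\cC$.

If $Y\subseteq X$ is balanced, then the union of $Y$ and all links decomposes into members of $\cC$. Indeed, the routes of $Y$ sum to an integer circulation $f$ with $|f|\le\kappa$. Express $-f$ as a sum of squares by Lemma \ref{lem:cube}, and take the cycles of these routes and squares. On each hypercube edge they use equally many links in the two directions. Lemma \ref{lem:template} pairs off the remaining links.

\smallskip\noindent\textbf{Triangles.}
We attach to each cycle $v_1\dots v_{3j}$ of $\cC$ a gadget in the style of the transformers of \cite{BKLO}. Here $v_i$ is in part $i$ modulo $3$. On new vertices, take a connected tripartite union $J$ of $j$ edge-disjoint triangles, with each vertex in at most two of them. It has a directed Euler circuit $u_1\dots u_{3j}$ with $u_i$ in part $i+2$. The gadget consists of $J$ and the edges $u_iv_i$ and $u_iv_{i+1}$. These edges are distinct, since $u_{i-1}$ and $u_i$ are in different parts.

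The triangles $u_{i-1}u_iv_i$ decompose the gadget. The triangles $v_iv_{i+1}u_i$ and the $j$ triangles of $J$ decompose its union with the cycle. Let $\cF$ be the family of all these triangles, and let $\Gamma_0$ be the union of $X$, the links and the gadgets. Each edge is in $O(1)$ members of $\cF$. For every balanced $Y\subseteq X$, a subfamily of $\cF$ decomposes $(\Gamma_0\setminus X)\cup Y$.

\smallskip\noindent\textbf{Boosters.}
Let $t$ be the least odd integer with $t\ge\log_2n$. Consider $rcs\in\cF$, with $r,c,s$ in parts $1,2,3$. Its \emph{booster} has a new vertex $s'$ in part $3$ and a path $r=x_0,x_1,\dots,x_t=c$, whose inner vertices are new and alternate between parts $2$ and $1$. Join $s'$ to all vertices of the path, and $s$ to the inner ones. For $a\in\{s,s'\}$ let
\[
\cT(a)=\{a_ix_ix_{i+1}:0\le i<t\},
\]
where $a_0=a$ and the $a_i$ alternate between $s$ and $s'$. Note that $a_{t-1}=a$. The family $\cT(s')$ decomposes the booster, and $\cT(s)\cup\{rcs'\}$ decomposes its union with the triangle $rcs$.

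Let $\Gamma$ be the union of $\Gamma_0$ and all boosters. For every balanced $Y\subseteq X$, we can decompose $(\Gamma\setminus X)\cup Y$ by choosing one of these two families for each booster.

In $\Gamma_0$, hypercube vertices have degree $O(\xi nh^2)$, other vertices have degree $O(1)$, and there are $O(\xi n^2h^2)$ edges. The boosters multiply degrees and the number of edges by $O(t)$. Hence
\[
\Delta(\Gamma)=O(n/\log^2n),\qquad|\Gamma|=O(n^2/\log^2n).
\]

\subsection{The embedding}

We construct a part-preserving map $\phi:V(\Gamma)\to V$ that fixes $V$ and sends the edges of $\Gamma$ to distinct edges of $G$. Order the vertices as follows: $V$, the other hypercube vertices, the rest of $\Gamma_0$, all the vertices $s'$, and finally the inner vertices of the booster paths, one path at a time. Every vertex outside $V$ has $O(1)$ earlier neighbors.

The \emph{load} of $w\in V$ is the sum of the degrees in $\Gamma$ of the vertices mapped to $w$ so far. For $x\notin V$, choose $w=\phi(x)$ uniformly in the correct part, subject to three rules:
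\begin{itemize}
\item the load of $w$ is at most $n/\log n$;
\item for each earlier neighbor $y$ of $x$, the pair $\phi(y)w$ is an unused edge of $G\setminus X$;
\item $w\ne\phi(y)$ whenever $y$ precedes $x$ and they have a common neighbor after $x$.
\end{itemize}
By the third rule, the earlier neighbors of a vertex have distinct images, so $\phi$ is injective on edges. Loads never exceed $2n/\log n$. The rules exclude $O(n/\log n)$, $o(n)$ and $O(\Delta(\Gamma))$ vertices, respectively, so there are always at least $n/2$ choices.

Let $B=\phi(\Gamma\setminus X)$, and let $\cD(Y)$ be the image of the decomposition found above. Then (a) holds. The bound on loads also shows that for every $g:V\to[0,\infty)$, and every outcome,
\begin{equation}\label{eq:load}
\frac1n\sum_{x\in V(\Gamma)}\deg_\Gamma(x)\,g(\phi(x))\le\frac{2}{\log n}\sum_{w\in V}g(w).
\end{equation}

\subsection{The moment estimates}

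To prove (b), first fix $X$. When $x$ is placed, let $Z_x$ be the number of new edges that land in $U$. Given the past, $\E\lambda^{Z_x}\le e^{b_x}$, where
\[
b_x=\frac{C_\lambda}{n}\sum_{y}\deg_U(\phi(y)),
\]
the sum is over the earlier neighbors of $x$, and $C_\lambda$ is a constant. Thus $\E\prod_x\lambda^{Z_x}e^{-b_x}\le1$. By \eqref{eq:load}, always $\sum_xb_x=O_\lambda(|U|/\log n)$. Since also $\E\lambda^{|U\cap X|}\le(1+o(1))e^{\lambda\xi|U|}$, we obtain (b).

For (c), fix a packing $S$. For a vertex $x$ of $\Gamma$, let $d(x)$ be the number of triangles of $S$ containing $\phi(x)$. Let $\chi(xy)$ and $\chi(xyw)$ be the indicators of $\phi(xy)\in\partial S$ and $\phi(xyw)\in S$. For each booster put $\Lambda_a=(1+z)^{|\phi(\cT(a))\cap S|}$. Then
\begin{equation}\label{eq:product}
\max_Y\,(1+z)^{|\cD(Y)\cap S|}\le\prod_{rcs\in\cF}(1+z)^{\chi(rcs')}\max(\Lambda_s,\Lambda_{s'}).
\end{equation}
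We take expectations in the reverse of the embedding order.

\smallskip\noindent\textbf{The paths.}
Condition on everything placed before the path of a given booster. Expanding $\Lambda_a$ gives
\[
\E\Lambda_a=\sum_{T\subseteq\{0,\dots,t-1\}}z^{|T|}\Pr[\chi(a_ix_ix_{i+1})=1\text{ for all }i\in T].
\]
Any $j$ inner vertices of the path have prescribed images with probability at most $(2/n)^j$. Split $T$ into maximal runs of consecutive indices. These span disjoint sets of path vertices. Since $S$ is a packing, the image of one path vertex of a run determines the images of all the others.

A run of length $j$ that starts at $i$ and reaches neither end of the path has $j+1$ inner vertices and at most $d(a_i)$ possible images. It contributes a factor of at most $z^j(2/n)^{j+1}d(a_i)=2^{-j}\cdot2d(a_i)/n$. A run that reaches exactly one end has $j$ inner vertices, and contributes at most $2^{-j}\chi(ar)$ or $2^{-j}\chi(ac)$. The run that reaches both ends contributes at most $z^t(2/n)^{t-1}\chi(ar)\le\chi(ar)$, by the choice of $t$. Summing over the lengths of the runs,
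\begin{align*}
\E\Lambda_a&\le(1+\chi(ar))(1+\chi(ac))\prod_{i<t}\Big(1+\frac{2d(a_i)}n\Big)+\chi(ar)\\
&\le3^{\chi(ar)+\chi(ac)}\exp\big(2t(d(s)+d(s'))/n\big).
\end{align*}
As $\Lambda_s,\Lambda_{s'}\ge1$, we have
\[
\E\max(\Lambda_s,\Lambda_{s'})\le\E\Lambda_s+\E\Lambda_{s'}-1\le\E\Lambda_s\cdot\E\Lambda_{s'}.
\]
Each booster contributes at least $t-1$ to the degrees of $s$ and $s'$. So by \eqref{eq:load}, the exponential factors of all boosters multiply to $e^{O(|S|/\log n)}$. After all paths are averaged out, \eqref{eq:product} is at most
\[
e^{O(|S|/\log n)}\prod_{rcs\in\cF}3^{\chi(sr)+\chi(sc)}\cdot3^{\chi(s'r)+\chi(s'c)}(1+z)^{\chi(rcs')}.
\]

\smallskip\noindent\textbf{The vertices $s'$.}
Given everything placed before $s'$,
\begin{align*}
\E\,3^{\chi(s'r)+\chi(s'c)}(1+z)^{\chi(rcs')}&\le1+8\cdot\frac{2(d(r)+d(c))}{n}+9z\cdot\frac{2\chi(rc)}{n}\\
&\le6^{\chi(rc)}\exp\big(16(d(r)+d(c))/n\big).
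\end{align*}
Each booster contributes to the degrees of $r$ and $c$, so \eqref{eq:load} again bounds the product of the exponential factors by $e^{O(|S|/\log n)}$.

\smallskip\noindent\textbf{The graph $\Gamma_0$.}
Apart from these exponential factors, what remains is at most
\[
\prod_{rcs\in\cF}6^{\chi(rc)+\chi(sr)+\chi(sc)}\le\lambda^{|\partial S\cap(X\cup B)|}
\]
for an absolute constant $\lambda$, because each edge is in $O(1)$ members of $\cF$. Now (c) follows from (b) with $U=\partial S$. \qed

\appendix

\section{Random Matchings in Linear Hypergraphs}\label{app:match}

We use two known results. The first is the distributional form of the Lov\'asz local lemma; see \cite{HSS}.

\begin{thm}\label{thm:lll}
Consider finitely many bad events determined by independent random variables. Suppose that each shares variables with at most $d$ others and has probability at most $x(1-x)^d$, where $0<x<1$. Then with positive probability no bad event occurs. If an event shares variables with at most $j$ bad events, conditioning on this multiplies its probability by at most $(1-x)^{-j}$.
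\end{thm}

The second is a special case of the ``nibble with reserves'' theorem of Delcourt and Postle \cite{DP22}, as stated in \cite[Theorem 2.8]{DP24}.

\begin{thm}\label{thm:reserves}
There is $\alpha>0$ such that the following holds for all large $d$. Let $\cH$ be a linear $3$-uniform hypergraph with vertex partition $A\cup B$. Let $\cH_1$ consist of the edges inside $A$, and $\cH_2$ of the edges with exactly one vertex in $A$. Suppose that each vertex of $A$ has degree between $d-d^{3/4}$ and $d$ in $\cH_1$ and at least $d^{1-\alpha}$ in $\cH_2$, and that each vertex of $B$ has degree at most $d$ in $\cH_2$. Then $\cH$ has a matching that covers $A$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:mark}]
By linearity, every count is binomial with at most $2D$ trials. By Hoeffding's inequality, the bad event that a count at $v$ deviates by more than $D^{2/3}$ has probability at most $6e^{-D^{1/3}}$. Each bad event involves at most $4D$ marks, and each mark is involved in at most $4D$ bad events. Apply Theorem \ref{thm:lll} with $d=16D^2$ and $x=12e^{-D^{1/3}}$, and note that $(1-x)^{-4D}\le\exp(e^{-D^{1/4}})$ for large $D$.
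\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:match}]
Assume that $\eps\le1/2$. Let $D_0$ be large in terms of $\eps$, and put $\delta=D_0^{-1/3}$ and $C=4D_0$. Start with $D'=D$. While $D'\ge2D_0$, mark edges with probability $1/2$, conditioned as in Lemma \ref{lem:mark}. Keep only the marked edges, and halve $D'$.

Such a step increases the relative error in the degrees by at most $2(D')^{-1/3}$, so the total relative error is always $O(D_0^{-1/3})$. At the end, $D_0\le D'<2D_0$. The factors $\exp(e^{-(D')^{1/4}})$ from the successive steps have product at most $2$. Hence $T$ survives with probability at most $(2D'/D)^{|T|}\le(C/D)^{|T|}$.

Next mark vertices with probability $\theta=\eps/2$, again conditioned as in Lemma \ref{lem:mark}. Let $B$ be the set of marked vertices and $A$ its complement. Up to errors of $O(D_0^{2/3})$, the three kinds of degree in Theorem \ref{thm:reserves} are
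\[
(1-\theta)^2D',\qquad\theta^2D',\qquad2\theta(1-\theta)D'.
\]
Since $\theta\le1/4$ and $D_0$ is large, that theorem applies with $d=(1-\theta)^2D'+O(D_0^{2/3})$. Let $M$ be a matching of surviving edges that covers $A$. If $M$ misses $U$ then $U\subseteq B$. Given the surviving edges, this has probability at most $(2\theta)^{|U|}=\eps^{|U|}$.
\end{proof}

\section{Regular Families of Triangles}\label{app:boost}

We regard a function on the edges of $K$ as a flow, using the orientation. For a weighting $w$ of triangles, let $\partial w(e)$ be the total weight of the triangles containing $e$. Then $\partial w$ is a circulation. The next lemma is an approximate converse. It is proved by averaging cones, a method familiar from filling inequalities \cite{Gr}.

\begin{lem}\label{lem:fill}
Let $Q$ be $\eta$-typical with $\eta\ge n^{-1/100}$, and let $f$ be a flow on $Q$ with $|f|\le a$ and $|\dv f|\le b$. There is a real weighting $w$ of the triangles of $Q$ with
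\[
|w|=O\big(a/(\eta^2n)\big),\qquad|f-\partial w|=O\big(b/(\eta n)\big).
\]
The implied constants are absolute.
\end{lem}

\begin{proof}
Let $F$ be either $Q[V_1\cup V_2]$, with $N=n$, or the graph induced on the neighborhood of some $s\in V_3$, with $N=\eta n$. Up to factors $1+o(1)$, the sides of $F$ have size $N$, its degrees are $\eta N$, and its codegrees are $\eta^2N$.

For $x\in V(F)$ define a random walk $\pi_x$ in $F$, ending at a uniformly random vertex $y\in V(F)\cap V_1$. If $x\in V_1$, walk to $y$ through a uniform common neighbor of $x$ and $y$. If $x\in V_2$, first step to a uniform neighbor, and continue in the same way. A given walk of length $j\in\{2,3\}$ from $x$ has probability at most $2(\eta N)^{-j}$, and an edge is on $O((\eta N)^{j-1})$ walks of length $j$. So for each $e\in F$,
\begin{equation}\label{eq:walk}
\sum_x\E[\text{number of times }\pi_x\text{ traverses }e]=O(1/(\eta N)).
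\end{equation}
If a walk $x_0\dots x_j$ lies in the neighborhood of $s$, its \emph{cone} from $s$ is the sum of the triangles $sx_ix_{i+1}$, each with the sign for which its boundary is the flow $s\to x_i\to x_{i+1}\to s$. The boundary of the cone is the closed walk $sx_0\dots x_js$.

We first remove the flow at $V_3$. For $s\in V_3$ and each neighbor $x$ of $s$, take $f(s,x)$ times the expected cone from $s$ of the walk $\pi_x$ in the neighborhood of $s$. Let $w_1$ be the sum. By \eqref{eq:walk}, $|w_1|=O(a/(\eta^2n))$, and hence $|\partial w_1|=O(a)$. On $(s,x)$, the flow $f-\partial w_1$ equals $\Pr[y=x]\dv f(s)=O(b/(\eta n))$. Its restriction $f'$ to $Q[V_1\cup V_2]$ therefore has $|f'|=O(a)$ and $|\dv f'|=O(b)$.

Now let $F=Q[V_1\cup V_2]$. For each edge $u\to v$ of $F$, sample $\pi_u$ and $\pi_v$ with the same endpoint, and otherwise independently. The edge, followed by $\pi_v$ and the reverse of $\pi_u$, is a closed walk of length $6$. Take its cone from a uniform common neighbor $s\in V_3$ of its vertices. Let $w_2$ be the sum of the expected cones, with coefficients $f'(u,v)$. Then
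\[
\partial w_2=f'-\sum_x\dv f'(x)\,\E\pi_x,
\]
so $|f'-\partial w_2|=O(b/(\eta n))$ by \eqref{eq:walk}.

Given $uv$, a particular closed walk and apex have probability
\[
O\Big(\frac1n\cdot\frac1{\eta^2n}\cdot\frac1{\eta n}\cdot\frac1{\eta^2n}\cdot\frac1{\eta^6n}\Big)=O(\eta^{-11}n^{-5}).
\]
By typicality, an edge in the neighborhood of $s$ lies on $O((\eta^2n)^3\eta^3n+n^3)=O(\eta^9n^4)$ closed walks of length $6$ in that neighborhood. The term $n^3$ accounts for walks with a repeated vertex. Thus $|w_2|=O(a/(\eta^2n))$, and we take $w=w_1+w_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boost}]
Let $w_0$ give weight $1/(\eta^2n)$ to each triangle of $Q\cup Y$ with at least two edges in $Q$. On $Y$ we have $\partial w_0=1+o(1)$ by typicality. On $Q$ we have $\partial w_0=1\pm3\eps_0$ by typicality and \eqref{eq:sparseY}. The flow $1-\partial w_0$ on $Q\cup Y$ has divergence $o(\eta n)$. So does its restriction $f$ to $Q$, because $\Delta(Y)\le\eta n$.

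Lemma \ref{lem:fill} gives a weighting $w$ of the triangles of $Q$ with $|w|=O(\eps_0/(\eta^2n))$ and $\partial(w_0+w)=1+o(1)$ on $Q\cup Y$. If $\eps_0$ is small enough, then $0\le w_0+w\le2/(\eta^2n)$. Keep each triangle independently with probability $\eta^2n(w_0+w)/2$. By Chernoff's inequality, the resulting family has the required property w.h.p.
\end{proof}

\end{document}
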